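\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Instability of vortex rings in Beltrami flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 76B47, 76E30}
\keywords{Vortex rings, Beltrami fields, nonlinear instability, trace formula}

\begin{abstract}
We prove that every smooth axisymmetric Beltrami vortex ring with nested invariant tori is an orbitally unstable traveling wave of the 3d Euler equations in the energy norm. The ring need not be thin. The proof uses a trace formula to turn the growth of short waves on one torus into unstable eigenvalues. It also gives a criterion for nonlinear instability of general vortex rings with swirl.
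\end{abstract}

\maketitle

\section{Introduction}

The motion of an ideal fluid in the whole space is governed by the Euler equations
\begin{equation}\label{euler}
v_t+v\cdot\nabla v+\nabla q=0,\quad \nabla\cdot v=0,\quad x\in\R^3 .
\end{equation}
A vortex ring is an axisymmetric traveling wave
\begin{equation}\label{wave}
v_*(x,t)=u(x+u_\infty t)-u_\infty
\end{equation}
whose vorticity $\omega=\nabla\times u$ is confined to a solid torus. Its profile $u$ is a steady flow tending to the constant $u_\infty$ at infinity. This paper concerns the stability of such waves.

For rings and disturbances that are axisymmetric \textit{without swirl}, the variational approach of Benjamin \cite{Ben} leads to orbital stability. This has been carried out for Hill's vortex \cite{Choi}, for thin rings \cite{CQYZZ} and for sets of energy maximizers \cite{AW}. The approach relies on the transport of $\omega^\theta/r$, which fails in the presence of swirl.

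A basic class of rings \textit{with swirl} consists of the Beltrami fields
\begin{equation}\label{beltrami}
\nabla\times u=fu,\quad \nabla\cdot u=0\quad\text{in }\R^3,\qquad u\to u_\infty\quad\text{as }|x|\to\infty,
\end{equation}
with a compactly supported factor $f$. Turkington \cite{Tu} found such rings with a discontinuous factor. Abe \cite{Abe} constructed rings with a continuous factor whose level sets are nested tori, and Cao and Zhan \cite{CZ} constructed thin rings for general profiles, including smooth ones. Both papers raise the question of whether these waves are stable.

Formal and numerical studies suggest that vortex rings are unstable in 3d, e.g. \cite{WT}, \cite{HF}, \cite{LSB}. For rings with swirl, Lifschitz and Hameiri \cite{LH} found growing solutions to the ordinary differential equations for short waves, cf. \cite{FV}. Dai \cite{Dai} recently verified such growth for compactly supported flows of Gavrilov type. Growth of short waves produces \textit{essential} spectrum of the linearized evolution \cite{Vi}. It does not by itself produce an eigenvalue, or nonlinear instability in the energy norm. The reason is that a wave packet becomes nonlinear once its gradient is of order one, and at that time its energy tends to zero with its wavelength. Accordingly, the general theorem of \cite{FSV} measures instability in $H^s$, $s>5/2$. For straight vortex columns, where the eigenvalue problem reduces to an ordinary differential equation, Albritton and O\.za\'nski \cite{AO} constructed the ring modes of Leibovich and Stewartson \cite{LS} and proved nonlinear instability. We know of no corresponding theorem for vortex rings with swirl.

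Our purpose is to show that vortex rings in Beltrami flows are unstable in the energy norm, whatever their thickness. We consider rings whose core is filled by nested tori around a circle, with $\omega\in C^{\alpha_0}$ for some $0<\alpha_0\le\infty$. The precise definition is in Section 2.

\begin{thm}\label{main}
Let $u$ be a vortex ring satisfying \eqref{beltrami}. Assume either that $u$ is smooth or that the cross section of its core is convex.
\begin{itemize}
\item[(i)] There is $\sigma_0>0$ such that, for infinitely many azimuthal wave numbers, the Euler equations linearized at $u$ have a solution $e^{\lambda t}v_1$ with $0\neq v_1\in L^2(\R^3)$ and $\re\lambda>\sigma_0$.
\item[(ii)] For each non-integer $0<\alpha<\alpha_0$, there is a classical solution $v$ of \eqref{euler} on $-\infty<t\le0$ such that
\[
\lim_{t\to-\infty}\|v(t)-v_*(t)\|_{L^2\cap C^{1+\alpha}}=0,
\]
while $v(0)$ has positive $L^2$-distance from the set of all solenoidal fields that are axisymmetric about some axis.
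\end{itemize}
In particular, $v_*$ is orbitally unstable in $L^2$ under disturbances that are arbitrarily small in $L^2\cap C^{1+\alpha}$.
\end{thm}

The last assertion follows by taking $v(-t)$, with large $t$, as initial data. These solutions remain classical until they have moved a fixed distance from every translate and rotation of the ring.

Theorem \ref{main} is deduced from Theorem \ref{key}, which does not assume the Beltrami property. It states that exponential growth of short waves on a single non-degenerate torus implies (i) and (ii).

For rings of finite regularity, such as those of \cite{Abe}, convexity is used only to see that the period of the stream lines has a non-zero derivative at the boundary of the core. We do not know whether this derivative can vanish for a thick ring of \cite{Abe}. For smooth rings no such condition is needed. Stability under axisymmetric disturbances is not decided here.

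We do not construct eigenfunctions by asymptotic expansion. Instead, we identify the unstable eigenvalues with the zeros of a Fredholm determinant, as was done in 2d in \cite{LV}. Absence of zeros would bound the growth of a trace of the linearized evolution. We contradict this bound by computing a singularity of the trace at a long closed orbit. The idea of detecting spectrum from such singularities comes from the theory of resonances \cite{SZ}, \cite{JZ}. For (ii), we combine the high order approximation of Grenier \cite{Gr} with a Lagrangian formulation, cf. Lin and Zeng \cite{LZ}. No spectral gap is required.

\section{The short wave equation}

\subsection{Invariant tori}
Let $(r,\theta,z)$ be cylindrical coordinates, $O_\theta$ the rotation about the $z$-axis, and $Y=re_\theta$ its generator. By a \textit{vortex ring} we mean an axisymmetric steady Euler flow $u\in C^{1+\alpha_0}(\R^3)$, with $u-u_\infty\in L^2$ and stream function $\Psi(z,r)$, that has the following two properties.

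\begin{itemize}
\item[(R1)] The vorticity and the swirl vanish outside a closed solid torus $V$, and $\partial V\subset\operatorname{spt}\omega$. The cross section $\overline\Omega\subset\{r>0\}$ of $V$ is a topological disk, with $\Psi>0$ in $\Omega$ and $\Psi=0$ on $\partial\Omega$. The function $\Psi$ has only one critical point in $\overline\Omega$, near which $\Psi=l_0-y_1^2-y_2^{2\nu}$ in suitable smooth coordinates, for some integer $\nu\ge1$.
\item[(R2)] In $V$,
\begin{equation}\label{rep}
u=\nabla\Psi\times\nabla\theta+\Gamma(\Psi)\nabla\theta,\qquad \omega=fu+gY,\qquad f=\Gamma'(\Psi),\quad g=-\Pi'(\Psi).
\end{equation}
The functions $\Gamma'(l)$ and $\Pi'(l)$, extended by zero to $l\le0$, are of class $C^{\alpha_0}$. They are smooth on $(0,l_0]$, and each of their derivatives is bounded by a power of $1/l$.
\end{itemize}

Here $\Pi$ is the Bernoulli pressure, and \eqref{beltrami} means $g=0$. The stream function solves the Grad--Shafranov equation
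\begin{equation}\label{GS}
-(\partial_z^2+\partial_r^2-r^{-1}\partial_r)\Psi=\Gamma\Gamma'(\Psi)-r^2\Pi'(\Psi).
\end{equation}
By interior elliptic estimates, each derivative of $u$ inside $V$ is bounded by a power of $1/\Psi$.

The normal form in (R1) holds at a non-degenerate maximum. It also holds at an isolated maximum where $\Psi$ is analytic with non-zero Hessian, which is the situation for the power functions $\Gamma$ of \cite{Abe}. The thin Beltrami rings of \cite{CZ} give examples for both hypotheses of Theorem \ref{main}. They have $\Gamma=H/\varepsilon$, where one may take $H=l_+^{\gamma}$ with $\gamma>1$, or the smooth function $H=l_+^2e^{-1/l}$. Their cores have diameter comparable to $\varepsilon$, their circulation is fixed, and $\Psi\le C$. After dilation by $1/\varepsilon$, $\Psi$ converges along subsequences in $C^2_{\rm loc}$ to a logarithmic potential $\varphi$ with $-\Delta\varphi=HH'(\varphi)$. This limit is radially decreasing by the moving plane method \cite[Chapter 4]{Fr}. Thus (R1) holds and $\Omega$ is convex for small $\varepsilon$.

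Let $\Sigma(l)$ be the torus $\{\Psi=l\}$. We write $T(l)$ for the period of the $(z,r)$-component of a stream line on $\Sigma(l)$, and $\Theta(l)$ for the angle gained in one period:
\begin{equation}\label{Theta}
\Theta(l)=\Gamma(l)a(l),\qquad a(l)=\int_0^{T(l)}r^{-2}\dd t.
\end{equation}
The functions $T$ and $a$ are smooth on $(0,l_0)$ and of class $C^{1+\alpha_0}$ across $l=0$. Near $l_0$ we set $l_0-l=\rho^{2\nu}$ and rescale $(y_1,y_2)$ by $(\rho^\nu,\rho)$. This gives
\begin{equation}\label{center}
T=\rho^{1-\nu}T_1(\rho),\quad \Theta=\rho^{1-\nu}\Theta_1(\rho),\quad T_1(0)>0,\quad \Theta_1(0)=\Omega_0T_1(0),
\end{equation}
with smooth $T_1,\Theta_1$, where $\Omega_0$ is the angular velocity on the central circle. In particular, $\inf T>0$.

We fix a cut-off $\chi(\Psi)$ that equals one near $V$ and is supported in a slightly larger invariant solid torus. We set $\tu=\chi(\Psi)u$ and denote its flow by $\Phi_t$. This flow preserves volume, $Y$ and $\omega$.

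Since $\nabla\Psi=Y\times u$, a vector $N$ with $N\cdot\nabla\Psi=1$ satisfies $\det(N,Y,u)=1$. Differentiating $\Phi_{T(\Psi)}(x)=O_{\Theta(\Psi)}x$ in $V$, we see that $O_{-\Theta}D\Phi_T$ fixes $u$ and $Y$, and that
\begin{equation}\label{shear}
O_{-\Theta}D\Phi_TN=N+e,\qquad e=\Theta'Y-T'u .
\end{equation}

\begin{prop}\label{flow}
For $\varepsilon>0$ and $\alpha<\alpha_0$, we have $\|D\Phi_t\|_{C^\alpha}\le Ce^{\varepsilon|t|}$. On $V\cap\{\Psi\ge\delta\}$, each derivative of $\Phi_t$ is bounded by $Ce^{\varepsilon|t|}$ times a power of $1/\delta$.
\end{prop}

\begin{proof}
For each fixed $x$, $|D\Phi_t(x)|$ grows at most polynomially. On a torus this follows from \eqref{shear} and the time change by $\chi(\Psi)$. On the central circle it holds because the linearized motion in the $(z,r)$-plane has trace zero and non-negative determinant. Thus each $x\in\operatorname{spt}\tu$ has a neighborhood and a time $t_x\ge1$ such that $|D\Phi_{t_x}|<e^{\varepsilon t_x}$ on that neighborhood. A finite cover and the chain rule give $|D\Phi_t|\le Ce^{\varepsilon t}$, and negative times are treated in the same way. Higher derivatives and H\"older differences solve the same variational equation with a force of lower order. They are estimated by induction.
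\end{proof}

\subsection{The monodromy}
Let $P_k$ be the orthogonal projection onto $k^\perp$. Along a stream line, the wave vector $k$ and the displacement $\xi$ of a short wave obey
\begin{equation}\label{wkb}
\dot k=-{}^t(\nabla u)k,\qquad \dot\xi=(\nabla u)\xi+P_k(\xi\times\omega).
\end{equation}
This is the Lagrangian form of the system in \cite{FV}, \cite{LH}. It conserves $k\cdot\xi$, $k\cdot u$ and $k\cdot Y$.

Let $T'(l)\ne0$ and $x\in\Sigma(l)$. For $\kappa\in\R$, we define the initial vector $k=k(\kappa)$ by
\[
k\cdot u=\Theta',\qquad k\cdot Y=T',\qquad k\cdot N=\kappa .
\]
Then $k\cdot e=0$. By \eqref{shear}, $k$ returns to itself after the time $T$ and the rotation $O_{-\Theta}$. Let $\cM(l,\kappa)$ be the resulting return map for $\xi\in k^\perp$. Changing $x$ or $N$ only conjugates $\cM$ and translates $\kappa$. We set
\[
\sigma(l)=\frac1{T(l)}\sup_{\kappa\in\R}\log\big(\text{spectral radius of }\cM(l,\kappa)\big),
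\]
and, integrating along a stream line,
\[
c=\omega\cdot k=f\Theta'+gT',\qquad \langle X,X'\rangle=\int_0^T\frac{X\cdot X'}{|\nabla\Psi|^2}\dd t,\qquad \Delta=\langle u,u\rangle\langle Y,Y\rangle-\langle u,Y\rangle^2 .
\]
The next expansion is an analogue of Mercier's criterion in plasma physics \cite{Me}. Large normal wave numbers are also used in \cite{Dai}.

\begin{prop}\label{mercier}
We have $\det\cM=1$ and, locally uniformly in $l$,
\begin{equation}\label{trM}
\tr\cM(l,\kappa)=2+\frac{c\,(\langle e,e\rangle-c\Delta)}{\kappa^2}+O(|\kappa|^{-3})\quad\text{as }|\kappa|\to\infty .
\end{equation}
In particular, $\sigma(l)>0$ if
\begin{equation}\label{crit}
0<c\Delta<\langle e,e\rangle .
\end{equation}
\end{prop}

\begin{proof}
We transport $N$ by $D\Phi_t$ and set $\varepsilon=T'/\kappa$. The fields $e$ and $e'=\varepsilon N-Y$ solve $\dot\xi=(\nabla u)\xi$ and span $k^\perp$. Taking the inner product with $Y$ shows that $e'\times e=\varepsilon k$. For $\xi\perp k$,
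\[
P_k(\xi\times\omega)=\frac{c}{|k|^2}\,\xi\times k=\frac{c}{\varepsilon|k|^2}\big((\xi\cdot e)e'-(\xi\cdot e')e\big).
\]
Moreover, $k=\kappa\nabla\Psi+O(1)$. In the basis $(e,e')$, the coefficient matrix of \eqref{wkb} therefore has trace zero and equals
\[
\frac{\varepsilon c}{T'^2|\nabla\Psi|^2}\begin{pmatrix}e\cdot Y&-|Y|^2\\ |e|^2&-e\cdot Y\end{pmatrix}+O(\varepsilon^2).
\]
Its fundamental matrix $U$ at time $T$ has determinant one. Since $\langle e,e\rangle\langle Y,Y\rangle-\langle e,Y\rangle^2=T'^2\Delta$,
\[
\tr U=2-\det(U-I)=2-\frac{\varepsilon^2c^2\Delta}{T'^2}+O(\varepsilon^3),\qquad U_{21}=\frac{\varepsilon c\langle e,e\rangle}{T'^2}+O(\varepsilon^2).
\]
By \eqref{shear}, the basis returns as $(e,e'+\varepsilon e)$. Hence $\det\cM=1$ and $\tr\cM=\tr U+\varepsilon U_{21}$.
\end{proof}

\subsection{The boundary of the core}
For Beltrami flows we verify \eqref{crit} near $\partial V$. This requires some shear.

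\begin{prop}\label{twist}
If $\Omega$ is convex, then $T'(0)<0$. If $u$ is smooth, then $T'$ vanishes at most to finite order at $l=0$.
\end{prop}

\begin{proof}
Outside the core, $T=\oint|u|^{-1}\dd s$ and $|\nabla\Psi|=r|u|$. Since the flow there is irrotational, the outward normal derivative of $\log|u|$ is $-\varkappa$, where $\varkappa$ is the curvature of the level curve. Thus
\[
T'(0)=-2\oint_{\partial\Omega}\frac{\varkappa}{r|u|^2}\dd s,
\]
which is negative if $\Omega$ is convex.

Let $u$ be smooth. We first show that $\partial\Omega$ is analytic, by the translation argument of \cite{CE}. We take analytic coordinates $(s,y)$ near $\partial\Omega$, periodic in $s$, in which the level curves are graphs $y=h(s,l)$, $|l|\le l_1$. By \eqref{GS}, $h$ solves a quasi-linear elliptic equation that is analytic in all its arguments except $l$. Let $\phi\in C_c^\infty(-l_1,l_1)$ with $\phi(0)=1$. The function $h_\tau(s,l)=h(s+\tau\phi(l),l)$ has the same boundary values as $h$. It solves an equation given by an analytic map of $(\tau,h_\tau)\in\R\times C^{5/2}$ into $C^{1/2}$. For small $l_1$, the linearized Dirichlet problem at $\tau=0$ is invertible by the maximum principle in narrow domains. By the implicit function theorem, $h_\tau(s,0)=h(s+\tau,0)$ is analytic in $\tau$.

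It follows that the restriction of $\Psi$ to the exterior of $\Omega$, which solves a linear analytic elliptic equation, extends analytically across $\partial\Omega$. Hence $T|_{l\le0}$ is analytic up to $l=0$. Suppose that $T'$ vanishes there to infinite order. Then $T$ is constant on the maximal family of regular closed level curves $\{\Psi=l\}$, $l_*<l<0$, surrounding $\Omega$. Since $u$ is bounded, these curves have bounded length. As $l\to l_*$, a subsequence converges to a periodic orbit whose diameter is at least that of $\Omega$. A non-constant periodic orbit avoids the axis and is a regular level curve. The family therefore extends beyond $l_*$, a contradiction.
\end{proof}

\begin{lem}\label{edge}
Under the assumptions of Theorem \ref{main}, there is $l\in(0,l_0)$ such that
\begin{equation}\label{hyp}
T'(l)\ne0,\qquad (\Theta'/T')'(l)\ne0,\qquad \sigma(l)>0.
\end{equation}
\end{lem}

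\begin{proof}
By Proposition \ref{twist}, $l^{-\beta}T'(l)$ has a non-zero limit as $l\to0$ for some integer $0\le\beta<\alpha_0$. By (R2) and \eqref{Theta}, $\Theta'=o(l^\beta)$. Thus $\Theta'/T'\to0$ as $l\to0$. This ratio does not vanish identically on any interval $(0,l_1)$, because $\partial V\subset\operatorname{spt}\omega$.

By Sard's theorem, we can take a small regular value $y>0$ of $|\Theta'/T'|$. Let $l$ be the first level at which it is attained. The first two conditions in \eqref{hyp} hold, and $l\to0$ as $y\to0$. Moreover,
\[
|\Theta(l)|\le y\int_0^l|T'|\le Cl|\Theta'(l)|.
\]
Hence $f=(\Theta/a)'=(1+O(l))\Theta'/a$, and $0<c=f\Theta'\le Cy^2T'^2$. Near $\partial V$, $\Delta$ is bounded and $\langle e,e\rangle\ge T'^2/C$, since $u$ and $Y$ are linearly independent. Thus \eqref{crit} holds for small $y$.
\end{proof}

\subsection{A criterion for instability}
The rest of the paper proves the following result, in which $\Pi$ is arbitrary.

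\begin{thm}\label{key}
Let $u$ be a vortex ring having a level $l$ that satisfies \eqref{hyp}. Then the conclusions of Theorem \ref{main} hold, and $\sigma_0$ can be any number in $(0,\sigma(l))$.
\end{thm}

\section{A Fredholm determinant}

\subsection{Compactness}
Let $P$ be the Helmholtz projection on $L^2(\R^3;\mathbb C^3)$. The linearized equation for the displacement is $\xi_t=(A+K)\xi$, where
\[
A\xi=-\tu\cdot\nabla\xi+(\nabla\tu)\xi,\qquad K\xi=P(\xi\times\omega).
\]
The field $K\xi$ is the disturbance of the velocity. The group $e^{tA}$ is the push-forward by $\Phi_t$. By Proposition \ref{flow}, $(\lambda-A)^{-1}$ is uniformly bounded on each half plane $\re\lambda\ge\varepsilon>0$. We set
\[
B(\lambda)=K(\lambda-A)^{-1},\qquad\text{so that}\qquad \lambda-A-K=(I-B(\lambda))(\lambda-A).
\]
These operators commute with the rotations $R_\theta\xi=O_{-\theta}\xi(O_\theta\,\cdot)$. Let $L^2_n$ be the subspace on which $R_\theta=e^{in\theta}$, let $\pi_n$ be the projection onto it, and let $H_n$ be its solenoidal part. On $L_n^2$,
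\begin{equation}\label{sector}
Y\cdot\nabla\xi=in\xi+e_z\times\xi .
\end{equation}
We write $\mathfrak S_p$ for the Schatten class and $\langle n\rangle=1+|n|$.

The operator $K$ is of order zero and is not compact. The structure $\omega=fu+gY$ nevertheless makes it compact relative to $A$ on $H_n$.

\begin{prop}\label{schatten}
There is an integer $p\ge5$ such that, for $\re\lambda\ge\varepsilon>0$,
\[
\|B(\lambda)\|_{\mathfrak S_{p-1}(H_n)}\le C_\varepsilon(|\lambda|+\langle n\rangle).
\]
\end{prop}

\begin{proof}
Let $v\in H_n$, $\xi=(\lambda-A)^{-1}v$ and $\tilde Y=\chi(\Psi)Y$. All these fields are solenoidal. Hence
\[
\nabla\times(\xi\times\tu)=v-\lambda\xi,\qquad \nabla\times(\xi\times\tilde Y)=\tilde Y\cdot\nabla\xi-\xi\cdot\nabla\tilde Y .
\]
By \eqref{sector}, $P(\xi\times\tu)$ and $P(\xi\times\tilde Y)$ are bounded in $H^1$ by $C_\varepsilon(|\lambda|+\langle n\rangle)\|v\|_{L^2}$. We write
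\[
K\xi=fP(\xi\times\tu)+gP(\xi\times\tilde Y)+[P,f](\xi\times\tu)+[P,g](\xi\times\tilde Y).
\]
Multiplication by $f$ or $g$ from $H^1$ to $L^2$ belongs to $\mathfrak S_4$. The commutators act on fields supported in a fixed ball. Their kernels are $O(|x-x'|^{\alpha-3})$ for some $\alpha>0$, and $O(|x|^{-3})$ for large $|x|$. For such an operator $X$, a power of $X^*X$ has a bounded kernel on the ball. Thus $X$ belongs to some Schatten class.
\end{proof}

By the analytic Fredholm theorem, the resolvent of $A+K$ on $H_n$ is meromorphic in $\re\lambda>0$. Its poles are eigenvalues.

\subsection{An upper bound for the trace}
We expand $e^{t(A+\mu K)}=\sum_{i\ge0}\mu^iS_i(t)$ and set
\begin{equation}\label{cauchy}
S_{\ge p}(t)=\sum_{i\ge p}S_i(t)=\frac1{2\pi i}\oint_{|\mu|=2}e^{t(A+\mu K)}\frac{\dd\mu}{\mu^p(\mu-1)} .
\end{equation}

\begin{lem}\label{upper}
Let $t_0>1$ and $\phi\in C_c^\infty(t_0-1,t_0+1)$. The operator $\int\phi(t)S_{\ge p}(t)\pi_n\dd t$ has trace norm $O(\langle n\rangle^p)$. If $s\ge0$ and $A+K$ has no eigenvalue on $H_n$ with $\re\lambda>s$, then for each $\varepsilon>0$,
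\begin{equation}\label{trbound}
\Big|\tr\int\phi(t)S_{\ge p}(t)\pi_n\dd t\Big|\le C\langle n\rangle^pe^{(s+\varepsilon)t_0}\|\phi\|_{C^{p+2}},
\end{equation}
where $C$ is independent of $n$, $t_0$ and $\phi$.
\end{lem}

\begin{proof}
Take $s_*>s+\varepsilon$ so large that $\|B(\lambda)\|\le1/2$ and the Laplace transform of $S_{\ge p}$ converges for $\re\lambda\ge s_*$. The transform of $S_i$ is $(\lambda-A)^{-1}B(\lambda)^i$. With $\tilde\phi(\lambda)=\int\phi(t)e^{\lambda t}\dd t$,
\[
\int\phi S_{\ge p}\dd t=\frac1{2\pi i}\int_{\re\lambda=s_*}\tilde\phi(\lambda)(\lambda-A)^{-1}\sum_{i\ge p}B(\lambda)^i\dd\lambda .
\]
Since $B$ maps $L^2_n$ into $H_n$, Proposition \ref{schatten} shows that the integral converges in the trace norm on $L_n^2$, with the stated bound. Its trace may be computed on $H_n$.

Let $D_n(\lambda)=\det_p(I-B(\lambda))$ be the regularized determinant on $H_n$ \cite[Chapter 9]{Si}. It is holomorphic in $\re\lambda>0$, vanishes exactly at the eigenvalues, and satisfies $\log|D_n|\le C\|B\|_{\mathfrak S_p}^p$. For $\re\lambda\ge s_*$,
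\[
\log D_n=-\sum_{i\ge p}\frac{\tr B^i}{i},\qquad (\log D_n)'=\tr\Big((\lambda-A)^{-1}\sum_{i\ge p}B^i\Big).
\]
In particular, $|\log D_n|\le C(|\lambda|+\langle n\rangle)^p$ there. By assumption, $\log D_n$ extends holomorphically to $\re\lambda>s$. We apply the Borel--Carath\'eodory inequality on disks of radius $s_*-s-\varepsilon/2$ centered on the line $\re\lambda=s_*$. This gives $|(\log D_n)'|\le C(|\lambda|+\langle n\rangle)^p$ for $s+\varepsilon\le\re\lambda\le s_*$. Shifting the contour to $\re\lambda=s+\varepsilon$ yields \eqref{trbound}.
\end{proof}

\section{Singularities of the trace}

\subsection{Choice of closed orbits}
Assume \eqref{hyp} and fix $0<\sigma_0<\sigma_1<\sigma(l)$. We choose a compact interval $J$ of levels near $l$ on which
\[
T'\ne0,\qquad(\Theta'/T')'\ne0,\qquad\Theta'/T'\ne\Omega_0,
\]
and on which the spectral radius of $\cM$ exceeds $e^{\sigma_1T}$ for all $\kappa$ in a fixed interval.

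The trace of $R_\theta S_{\ge p}(t)$ is singular at the points $(t,\theta)=m(T(l),\Theta(l))$, $m\in\mathbb N$. Different tori could give singularities that cancel. We select points where this does not happen.

\begin{lem}\label{sep}
There exist an exponent $b$, a compact set $\mathcal K\subset\{l\in(0,l_0)\mid T'(l)\ne0\}$, a sequence $(t_j,\theta_j)$ with $t_j\to\infty$, and sets $\cZ_j\subset\mathcal K$ with the following properties.
\begin{itemize}
\item[(i)] The set $\cZ_j$ meets $J$. For each $l\in\cZ_j$, there is an even integer $m$ such that $t_j=mT(l)$ and $\theta_j=m\Theta(l)$ modulo $2\pi$.
\item[(ii)] For $x\in V$ and $|\theta-\theta_j|\le t_j^{-b}$,
\[
|O_{-\theta}\Phi_{t_j}(x)-x|\ge t_j^{-b}\big(|\theta-\theta_j|+\dist(\Psi(x),\cZ_j)\big).
\]
\item[(iii)] If $x\in V$ and $\Psi(x)\le t_j^{-b}$, then the $(z,r)$-components of $x$ and $\Phi_{t_j}(x)$ are at distance at least $t_j^{-b}$.
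\end{itemize}
\end{lem}

\begin{proof}
On $J$ we write $\Theta=G(T)$. Then $G''\ne0$ and $G'\ne\Omega_0$ on $I=T(J)$. We extend $G$ to $\R$ with bounded derivatives. For a large integer $j$, we seek $(t_j,\theta_j)=j(\tau,G(\tau))$ with $\tau$ in the middle half of $I$, by removing four sets of small measure. Only integers $m\le Cj$ will be relevant. In this proof, $b$ denotes various exponents independent of $j$.

Let $\varrho(l)=\min\{l,l_0-l\}$. By (R2) and the rescaling used for \eqref{center}, the functions $T,\Theta$ and their first two derivatives are $O(\varrho^{-b})$, and
\begin{equation}\label{lattice}
|O_{-\theta}\Phi_t(x)-x|\ge C^{-1}\varrho(l)^b\dist\big((t,\theta),\ \Z(T(l),\Theta(l))+\Z(0,2\pi)\big),\quad x\in\Sigma(l).
\end{equation}

\textit{Step 1.} We remove those $\tau$ for which
\[
\dist(j\tau,T(0)\Z)<1/j\quad\text{or}\quad\dist(j(G(\tau)-\Omega_0\tau),2\pi\Z)<1/j.
\]
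They have measure $O(1/j)$. Let $\delta_0=j^{-6\nu}$. If $0\le\Psi(x)\le2\delta_0$, then $\Phi_{t_j}$ moves the $(z,r)$-component of $x$ by at least $1/(Cj)$. If $\Psi(x)\ge l_0-2\delta_0$, the angular velocity along the orbit of $x$ is $\Omega_0+O(j^{-3})$. Thus $O_{-\theta}\Phi_{t_j}$ changes the angle of $x$ by at least $1/(2j)$ for $|\theta-\theta_j|\le j^{-2}$. This proves (iii), and also (ii) where $\varrho\le2\delta_0$.

From now on, we consider levels with $\varrho\ge\delta_0$. Let $\delta_1,\dots,\delta_4$ be negative powers of $j$, each sufficiently small in terms of the preceding ones.

\textit{Step 2.} We remove those $\tau$ for which $|j\tau-mT(l)|\le\delta_1^2$ and $|T'(l)|\le\delta_1$ for some $m$ and $l$. Divide the levels into intervals of length $\delta_1$. On an interval containing such an $l$, $T$ varies by $O(j^b\delta_1^2)$. Thus the removed measure is $O(j^b\delta_1)=o(1)$.

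\textit{Step 3.} We set $h_m(l)=m\Theta(l)-jG(mT(l)/j)$. Since $|h_m''|\le j^b$, the set where
\[
\dist(h_m,2\pi\Z)\le\delta_3,\qquad |h_m'|\ge\delta_2
\]
meets each interval of length $j^{-b}\delta_2/2$ in measure $O(\delta_3/\delta_2)$. We remove its images under $mT/j$, for all $m$. They have total measure $O(j^b\delta_3/\delta_2^2)=o(1)$.

For a remaining $\tau$, let $\cZ_j$ be the set of levels $l$ such that, for some $m$,
\[
mT(l)=j\tau,\qquad \dist(h_m(l),2\pi\Z)\le\delta_3.
\]
It contains the level in $J$ with $T=\tau$. At $l\in\cZ_j$ we have $|T'|>\delta_1$ and $|h_m'|<\delta_2$, so that $|\Theta'/T'-G'(\tau)|\le\delta_2/\delta_1$. In particular, $l$ belongs to
\[
E=\{l\in(0,l_0)\mid T'\ne0,\ \Theta'/T'\in G'(I)\}.
\]
On $E$ we define functions independent of $j$ by
\[
\tau_*=(G'|_I)^{-1}(\Theta'/T'),\qquad a_1=\tau_*/T,\qquad a_2=(a_1\Theta-G(\tau_*))/2\pi.
\]
For $l\in\cZ_j$, we have $|\tau_*-\tau|\le C\delta_2/\delta_1$. Since $\Theta/T$ is bounded, both $ja_1-m$ and $2\pi ja_2-h_m$ are $O(j\delta_2/\delta_1)$. Hence $m$ is the integer nearest to $ja_1(l)$, and
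\[
\cZ_j\subset E_j=\{l\in E\mid\dist(j(a_1,a_2),\Z^2)\le1/j\}.
\]

\textit{Step 4.} We equip $E$ with the measure $|T'|\dd l$. It is finite by \eqref{center}: if $\nu=1$, then $T$ has bounded variation, and if $\nu>1$, then $\Theta'/T'\to\Omega_0\notin G'(I)$ as $l\to l_0$.

Given $\varepsilon>0$, we choose an integer $Q$ and a compact set $\mathcal K\subset\{l\in E\mid Q(a_1,a_2)\in2\Z^2\}$ that exhausts $\{(a_1,a_2)\in\mathbb Q^2\}$ up to measure $\varepsilon$. If $(a_1,a_2)(l)\notin\mathbb Q^2$, then the set of $j\in Q\mathbb N$ with $l\in E_j$ has density zero, by equidistribution. Averaging over $j$ and using dominated convergence, we find infinitely many $j\in Q\mathbb N$ for which $E_j\setminus\mathcal K$ has measure at most $2\varepsilon$.

For these $j$, we remove those $\tau$ for which $\cZ_j\not\subset\mathcal K$. They have the form $mT(l)/j$, where $l\in E_j\setminus\mathcal K$ and $m$ is determined by $l$. Their Lebesgue measure is therefore at most $C\varepsilon$. We fix $\varepsilon$ so small that some $\tau$ remains. For $l\in\cZ_j\subset\mathcal K$, the number $ja_1$ is an even integer. Thus $m=ja_1$, $\tau=\tau_*$ and $h_m(l)=2\pi ja_2\in2\pi\Z$. This proves (i).

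It remains to prove (ii) for $l=\Psi(x)$ with $\varrho(l)\ge2\delta_0$. Let $|\theta-\theta_j|\le\delta_4$, and let $D$ be the distance in \eqref{lattice} for $t=t_j$. We may assume $D<\delta_4$, since otherwise (ii) follows from \eqref{lattice}. Let $m(T(l),\Theta(l))$ give the nearest lattice point. By Step 2, there is $l'$ with $mT(l')=t_j$ and $|l-l'|\le D/\delta_1$. Then $m\Theta(l')-\theta=O(j^bD/\delta_1)$ modulo $2\pi$, and hence $l'\in\cZ_j$. By (i), $|\theta-\theta_j|=O(j^bD/\delta_1)$. Now (ii) follows from \eqref{lattice}.
\end{proof}

By (i) and the compactness of $\mathcal K$, distinct points of $\cZ_j$ are at distance at least $1/(Ct_j)$.

For the rest of this section, times lie in $[0,t_j+1]$. We write $\Lambda$ for any quantity that is $O(e^{\varepsilon t_j})$ for every $\varepsilon>0$. It may depend on the orders of derivatives and expansions. In contrast, the exponent $C_0=\|\nabla u\|_\infty+2\|\omega\|_\infty$ below does not.

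\subsection{Removal of the boundary layer}
For an axisymmetric function $0\le\zeta\le1$ on $V$ and $|\mu|\le2$, let $S^\zeta(t)$ be the group on $L^2(V)$ generated by
\[
-u\cdot\nabla+\zeta(\nabla u+\mu K)\zeta .
\]
Its norm is at most $e^{C_0|t|}$. We define $S_{\ge p}^\zeta$ as in \eqref{cauchy}. Since $V$ is invariant and $K=K1_V$, we have $S^1=1_Ve^{t(A+\mu K)}1_V$ and $S_{\ge p}=S_{\ge p}1_V$.

\begin{prop}\label{local}
Let $F,F'\subset V$ be axisymmetric sets with $\dist(\Phi_{-t}F,F')\ge1/\Lambda$. Then for each $M$, uniformly in $\zeta$ and $\mu$,
\[
\|1_FS^\zeta(t)1_{F'}\pi_n\|_{\mathfrak S_1}\le\Lambda e^{C_0t}\langle n\rangle^{-M}.
\]
\end{prop}

\begin{proof}
We use two facts about $P$ acting on $V$. First, between axisymmetric sets at distance $1/\Lambda$, $P$ agrees with a rotation invariant smoothing operator. By \eqref{sector}, its trace norm on $L_n^2$ is then at most $\Lambda\langle n\rangle^{-M}$.

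Second, let $0\le h\le1$ be axisymmetric with Lipschitz constant $\Lambda$. Then
\[
\|[h,P]\|_{\mathfrak S_4}\le\Lambda,\qquad\|[h,P]\pi_n\|\le\Lambda\langle n\rangle^{-1/2}.
\]
Indeed, the kernel is bounded by $\Lambda|x-x'|^{-2}$, which gives the first bound. If we cut $P$ smoothly at $|x-x'|=\rho$, the near part contributes $\Lambda\rho$ to the second bound, and the far part contributes $C/(\rho\langle n\rangle)$ by \eqref{sector}. We take $\rho=\langle n\rangle^{-1/2}$.

Choose such functions $h_1,\dots,h_m$ that vanish on $F'$, with $h_1=1$ on $\Phi_{-t}F$ and $h_{i+1}=1$ within distance $1/\Lambda$ of $\operatorname{spt}h_i$. By Proposition \ref{flow}, the transported functions $h_i(s)=h_i\circ\Phi_{-s}$ obey the same bounds. The operators $X_i(s)=h_i(s)S^\zeta(s)1_{F'}\pi_n$ vanish at $s=0$. With $K'=\mu\zeta K\zeta$, Duhamel's formula gives
\[
X_i(s)=\int_0^sS^\zeta(s-s')\Big([h_i,K']X_{i+1}+h_iK'(1-h_{i+1})S^\zeta1_{F'}\pi_n\Big)(s')\dd s'.
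\]
We iterate this identity starting from $i=1$. Each resulting term contains either a factor of the first kind or $m-1$ commutators. The times of the groups in it add up to $t$. Taking $m=2M+5$ proves the claim.
\end{proof}

Let $\delta=t_j^{-b}/4$. We fix smooth functions $\zeta$ and $\eta$ of $\Psi/\delta$, with values in $[0,1]$. The function $\zeta$ increases from $0$ to $1$ on $\delta\le\Psi\le2\delta$, and $\eta$ does so on $3\delta\le\Psi\le4\delta$.

\begin{lem}\label{model}
Let $\phi(t)$ be a test function supported in $|t-t_j|\le t_j^{-b-1}$, with $\|\phi\|_{L^1}\le C$. Then $\int\phi\,\eta S_{\ge p}^\zeta\eta\,\pi_n\dd t$ has trace norm of polynomial growth in $n$, and
\[
\Big|\tr\int\phi\,\big(S_{\ge p}-\eta S^\zeta_{\ge p}\eta\big)\pi_n\dd t\Big|\le\Lambda e^{C_0t_j}\langle n\rangle^{-M}\quad\text{for each }M.
\]
\end{lem}

\begin{proof}
We divide $V\cap\{\Psi\le4\delta\}$ into at most $\Lambda$ axisymmetric cells $F_i$ with $\dist(\Phi_{-t}F_i,F_i)\ge1/\Lambda$. This is possible by Lemma \ref{sep} (iii) and Proposition \ref{flow}. Let $\eta_i=(1-\eta^2)^{1/2}1_{F_i}$. A trace class operator $X=X1_V$ satisfies $\tr X=\tr\eta X\eta+\sum_i\tr\eta_iX\eta_i$. For $X=\int\phi S_{\ge p}\pi_n\dd t$, the last sum obeys the claimed bound by Proposition \ref{local} and \eqref{cauchy}. Next, with $L=\nabla u+\mu K$,
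\[
\eta(S^1-S^\zeta)(t)\eta=\int_0^t\eta S^\zeta(t-s)\big(L(1-\zeta)+(1-\zeta)L\zeta\big)S^1(s)\eta\dd s .
\]
The supports of $\eta$ and $1-\zeta$ are invariant and lie at distance at least $\delta/C$. Thus Proposition \ref{local} applies to $(1-\zeta)S^1\eta$ and to $\eta S^\zeta(1-\zeta)$.
\end{proof}

\subsection{The leading coefficient}
Let $U(t)\xi=\xi\circ\Phi_{-t}$.

\begin{prop}\label{pdo}
The operator $U(-t)S^\zeta(t)$ is a classical pseudo-differential operator of order zero. On the levels where $\zeta=1$, its principal symbol at $(x,k)$ is the fundamental matrix of the second equation in \eqref{wkb}, with $\omega$ replaced by $\mu\omega$. Each homogeneous term of the symbol, each remainder, and their $t$-derivatives have seminorms at most $\Lambda e^{C_0t}$.
\end{prop}

\begin{proof}
The operator solves $X'=L(t)X$, $X(0)=I$, where $L(t)=U(-t)\zeta(\nabla u+\mu K)\zeta U(t)$. By Proposition \ref{flow} and invariance under changes of coordinates \cite[Chapter 7]{Ta}, $L(t)$ is classical of order zero with seminorms at most $\Lambda$. Both its $L^2$-norm and its principal symbol $L_0(t,x,k)$ are bounded by $C_0$. Commuting with derivatives gives, for integers $m\ge1$,
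\[
\|L(t)\xi\|_{H^m}\le C_0\|\xi\|_{H^m}+\Lambda\|\xi\|_{H^{m-1}}.
\]
By induction on $m$, the propagator from time $s$ to time $t$ is bounded on $H^m$ by $\Lambda e^{C_0(t-s)}$.

We determine the homogeneous terms $a_0,a_{-1},\dots$ of the symbol from the composition formula. They solve $\dot a_{-i}=L_0a_{-i}+F_i$, where $F_0=0$ and $F_i$ is linear in the derivatives of the preceding terms, with coefficients at most $\Lambda$. Their derivatives solve equations of the same form. Hence all of them are bounded by $\Lambda e^{C_0t}$. The sum of the first $2m$ terms solves the operator equation up to an error of order $-2m$. By Duhamel's formula, the remainder maps $H^{-m}$ to $H^m$ with norm at most $\Lambda e^{C_0t}$. Here $m$ is arbitrary. The bounds for $t$-derivatives follow from the equation.
\end{proof}

Let $\mathcal N(t;x,x-x')$ be the kernel of $U(-t)S^\zeta_{\ge p}(t)$. For $Z\ne0$ it has the standard expansion
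\begin{equation}\label{kernel}
\mathcal N(t;x,Z)=\sum_{i=0}^{M+3}\big(\mathcal N_i(t;x,Z)+\mathcal P_i(t;x,Z)\log|Z|\big)+(\text{a function of class }C^M).
\end{equation}
Here $\mathcal N_i$ is homogeneous of degree $i-3$ in $Z$, and $\mathcal P_i$ is a polynomial of that degree, equal to zero for $i<3$. All terms obey bounds $\Lambda e^{C_0t}$. If $O_{-\theta}\Phi_t$ has no fixed point in $V$, the kernel of $R_\theta\eta S_{\ge p}^\zeta(t)\eta$ is smooth near the diagonal. Its integral over the diagonal is
\begin{equation}\label{flat}
\cT(t,\theta)=\int_V\eta^2\tr\Big(O_{-\theta}\,\mathcal N\big(t;x,x-O_{-\theta}\Phi_t(x)\big)\Big)\dd x .
\end{equation}

\begin{lem}\label{sing}
For each $M$ and $0<\vartheta\le t_j^{-b}$,
\begin{equation}\label{expansion}
\vartheta^{M+2}\partial_\theta^M\cT(t_j,\theta_j+\vartheta)=\sum_{i=0}^Mc_{j,i}\vartheta^i+O(\Lambda e^{C_0t_j}\vartheta^{M+1}),
\end{equation}
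with constants $c_{j,i}$. For large $j$, $|c_{j,0}|\ge e^{\sigma_1t_j}/(Ct_j)$.
\end{lem}

\begin{proof}
By Lemma \ref{sep} (ii), the region $\dist(\Psi,\cZ_j)\ge t_j^{-2}$ contributes $O(\Lambda e^{C_0t_j})$ to $\partial_\theta^M\cT$. Near $\Sigma(l)$, $l\in\cZ_j$, we use a point of $\Sigma(l)$ and $y=\Psi-l$ as coordinates. Let $\rho=|(y,\vartheta)|$. By \eqref{shear} and Lemma \ref{sep},
\[
Z=x-O_{-\theta_j-\vartheta}\Phi_{t_j}(x)=\vartheta Y-ym\,e+O(\Lambda\rho^2),\qquad |Z|\ge\rho/\Lambda .
\]
Thus $Z/\rho$ is smooth and non-vanishing in polar coordinates for $(y,\vartheta)$, up to $\rho=0$. By \eqref{kernel}, the $M$-th $\vartheta$-derivative of the integrand in \eqref{flat} has the form
\[
\rho^{-3-M}F+O\big(\Lambda e^{C_0t_j}|\log\rho|\big),
\]
where $F$ is smooth in polar coordinates, with derivatives at most $\Lambda e^{C_0t_j}$. We expand $F$ in $\rho$ to order $M$. This gives homogeneous terms of degrees $i-3-M$, $0\le i\le M$, and an error $O(\Lambda e^{C_0t_j}\rho^{-2})$. The integrals of the homogeneous terms over $y\in\R$ are multiples of $\vartheta^{i-2-M}$. Their tails over $|y|\ge t_j^{-2}$ and the integral of the error are $O(\Lambda e^{C_0t_j}/\vartheta)$. This proves \eqref{expansion}, with
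\begin{equation}\label{c0}
\frac{(-1)^Mc_{j,0}}{(M+1)!}=\sum_{l\in\cZ_j}\int_{\Sigma(l)}\int_\R\tr\big(O_{-\theta_j}\mathcal N_0(t_j;x,Y-ym\,e)\big)\dd y\,\frac{\dd S}{|\nabla\Psi|} .
\end{equation}

Let $h(k)$ be even, homogeneous of degree zero and smooth for $k\ne0$, with inverse Fourier transform $\check h$. Then
\begin{equation}\label{slice}
\int_\R\check h(Y-ym\,e)\dd y=-\frac1{2\pi^2mT'^2}\ {\rm p.v.}\!\int_\R\big(h(k(\kappa))-h(\nabla\Psi)\big)\dd\kappa .
\end{equation}
To see this, use the coordinates $(k\cdot Y,k\cdot e,k\cdot N)$, whose Jacobian is $|T'|$. Integration in $y$ restricts $h$ to the plane $k\cdot e=0$. On this plane it suffices to check the harmonics $e^{2ia\varphi}$, $a\in\Z$, in the polar angle $\varphi$. Their inverse transforms at $(1,0)$ are
\[
\frac{(-1)^a|a|}\pi=-\frac1{2\pi^2}\ {\rm p.v.}\!\int_\R\big(e^{2ia\arctan\kappa'}-(-1)^a\big)\dd\kappa',
\]
and $\kappa=T'\kappa'$ gives \eqref{slice}.

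We apply \eqref{slice} to the principal symbol in Proposition \ref{pdo}. Its first $p$ Taylor coefficients in $\mu$ are iterated integrals of a bounded number of factors involving $D\Phi_s$ and $P_k$. By Proposition \ref{flow}, they and their $k$-derivatives are at most $\Lambda$. Subtracting them changes \eqref{c0} by $O(\Lambda)$. For $\mu=1$, the trace of $O_{-\theta_j}$ times the symbol at $k(\kappa)$ is $1+\tr\cM(l,\kappa)^m$, because $k\cdot\xi$ is conserved. By \eqref{trM}, it tends to $3$ as $|\kappa|\to\infty$. Since $\int_{\Sigma(l)}|\nabla\Psi|^{-1}\dd S=2\pi T$, the right-hand side of \eqref{c0} equals
\[
-\sum_{l\in\cZ_j}\frac{T(l)}{\pi mT'(l)^2}\int_\R\big(\tr\cM(l,\kappa)^m-2\big)\dd\kappa+O(\Lambda).
\]

Each $m$ is even. Thus $\tr\cM^m-2\ge0$ if $|\tr\cM|\ge2$. Otherwise $\tr\cM=2\cos\varphi$, and
\[
\tr\cM^m-2=2\cos m\varphi-2\ge-m^2(2-\tr\cM).
\]
By \eqref{trM} and the compactness of $\mathcal K$, each integral is at least $-Cm^2$. For the level in $J$, it is at least $e^{\sigma_1t_j}/C-Cm^2$. As $\cZ_j$ has $O(t_j)$ points, the lower bound follows.
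\end{proof}

\subsection{Existence of eigenvalues}

\begin{lem}\label{eigen}
For infinitely many $n$, the operator $A+K$ has an eigenvalue on $H_n$ with $\re\lambda>\sigma_0$.
\end{lem}

\begin{proof}
Suppose that there is no such eigenvalue for $|n|>n_0$. We fix a small $\varepsilon>0$ and then a large $M$, and set $d=e^{-\varepsilon t_j}$. Take $\phi_1\in C_c^\infty(1,2)$ with integral one and with vanishing moments of orders $1,\dots,M$. We define
\[
\phi(t)=\frac1{d^2}\phi_1\Big(\frac{t-t_j}{d^2}\Big),\qquad \psi(\theta_j+\vartheta)=(-\partial_\vartheta)^M\Big(\frac{\vartheta^{M+2}}d\phi_1\Big(\frac\vartheta d\Big)\Big).
\]
The coefficients $\hat\psi(n)=\int\psi e^{in\theta}\dd\theta$ satisfy
\begin{equation}\label{psi}
|\hat\psi(n)|\le C|n|^Md^{M+2},\qquad \sum_n\langle n\rangle^p|\hat\psi(n)|\le Cd^{1-p},
\end{equation}
and $\|\psi\|_{L^1}\le Cd^2$. We estimate in two ways the number
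\[
\mathcal I=\tr\iint\phi(t)\psi(\theta)R_\theta S_{\ge p}(t)\dd t\dd\theta=\sum_n\hat\psi(n)\tr\int\phi S_{\ge p}\pi_n\dd t .
\]

For $|n|>n_0$, we apply \eqref{trbound} with $s=\sigma_0$. For the other $n$, we apply it with $s$ equal to the growth bound of $e^{t(A+K)}$. By \eqref{psi},
\begin{equation}\label{I1}
|\mathcal I|\le Ce^{(\sigma_0+\varepsilon)t_j}d^{-3p-5}+Ce^{C_1t_j}d^{M-2p-4},
\end{equation}
where $C_1>C_0$ is independent of $M$.

By Lemma \ref{model} with exponent $M+2$, and by \eqref{psi}, replacing $S_{\ge p}$ with $\eta S^\zeta_{\ge p}\eta$ changes $\mathcal I$ by $O(\Lambda e^{C_0t_j}d^{M+2})$. On the support of $\phi\psi$, Lemma \ref{sep} (ii) gives
\[
|O_{-\theta}\Phi_t(x)-x|\ge t_j^{-b}d-Cd^2\ge d/\Lambda .
\]
The new operator is thus of trace class, with a compactly supported kernel that is continuous near the diagonal. By mollification, its trace is the integral of the kernel over the diagonal. This equals $\int\phi(t)F(t)\dd t$, where $F(t)=\int\psi(\theta)\cT(t,\theta)\dd\theta$.

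For $t_j\le t\le t_j+2d^2$, Proposition \ref{pdo} gives $|F^{(M+1)}(t)|\le\Lambda e^{C_0t_j}d^{-M-2}$. By Taylor's formula and the moment conditions,
\[
\int\phi F\dd t=F(t_j)+O(\Lambda e^{C_0t_j}d^M).
\]
Integrating by parts in $\theta$, and using \eqref{expansion} and the moment conditions again, we obtain $F(t_j)=c_{j,0}+O(\Lambda e^{C_0t_j}d^{M+1})$. Together with \eqref{I1}, this yields
\[
\frac{e^{\sigma_1t_j}}{Ct_j}\le|c_{j,0}|\le Ce^{(\sigma_0+(3p+6)\varepsilon)t_j}+Ce^{(C_1-(M-2p-4)\varepsilon)t_j}.
\]
We take $(3p+6)\varepsilon<\sigma_1-\sigma_0$ and $(M-2p-4)\varepsilon>C_1$. Sending $j\to\infty$ gives a contradiction.
\end{proof}

\section{Ancient solutions}

\subsection{The Lagrangian equation}
We fix a non-integer $0<\alpha<\alpha_0$. Let $\cY$ be the closure of $C_c^\infty$ in $C^\alpha\cap L^2(\R^3)$. It is a Banach algebra containing $\omega$, and $Q=I-P$ is bounded on it. We set
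\[
\mathcal E=\{\xi\in L^6\mid\nabla\xi\in\cY\},\qquad\|\xi\|_{\mathcal E}=\|\nabla\xi\|_{\cY}.
\]
For small real $\xi\in\mathcal E$, the map $X={\rm id}+\xi$ is a diffeomorphism. We define a solenoidal vorticity $w$ and its velocity $v$ by
\begin{equation}\label{push}
w\circ X=\frac{(\nabla X)\omega}{\det\nabla X},\qquad v=\nabla\times(-\Delta)^{-1}w .
\end{equation}
We consider the equation
\begin{equation}\label{lag}
\xi_t+\tu\cdot\nabla\xi=\cF(\xi),\qquad\cF(\xi)=v\circ X-(u-u_\infty)-\big(\nabla(u-\tu)\big)\xi .
\end{equation}
The field $u-\tu$ is smooth and vanishes near $V$. If $\xi$ solves \eqref{lag}, then $X_t=({\rm id}+\xi(t))\circ\Phi_t$ satisfies $\partial_tX_t=(u_\infty+v)\circ X_t$ near $V$. Since $\Phi_t$ preserves $\omega$ and volume, $w(t)$ is the image of $\omega$ under $X_t$ in the sense of \eqref{push}. This is Cauchy's vorticity formula. Hence $u_\infty+v$ solves \eqref{euler}.

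\begin{prop}\label{analytic}
The map $\cF$ is analytic from a neighborhood of $0$ in $\mathcal E$ into $\mathcal E$. It satisfies $\cF(0)=0$ and $\cF'(0)\xi=(\nabla\tu)\xi+K\xi$. Moreover, with $G=\nabla\xi$ and $\cR=\nabla\nabla\times(-\Delta)^{-1}$,
\begin{equation}\label{grad}
\nabla(\cF'(0)\xi)=(\nabla\tu)G+\cR(G\omega-\omega\tr G)+\mathcal C\xi,
\end{equation}
where $\mathcal C:\mathcal E\to\cY$ is compact.
\end{prop}

\begin{proof}
Let $Q_Xh=(Q(h\circ X^{-1}))\circ X$. Changing variables in the Poisson equation gives
\[
Q_Xh={}^t(\nabla X)^{-1}\big(I+Q(\mathsf a-I)\big)^{-1}Q\big(\det\nabla X\,(\nabla X)^{-1}h\big),
\]
where $\mathsf a=\det\nabla X\,(\nabla X)^{-1}\,{}^t(\nabla X)^{-1}$. By the Neumann series, $Q_X$ is analytic in $\xi$ as an operator on $\cY$. The entries of $\cR$ are linear combinations of those of $Q$. Thus the conjugated operator $\cR_X$ is also analytic, and so is
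\[
\nabla(v\circ X)=\cR_X\Big(\frac{(\nabla X)\omega}{\det\nabla X}\Big)\nabla X .
\]
The first variation of $w$ is $\nabla\times(\xi\times\omega)$, which gives the formula for $\cF'(0)$.

Differentiating the last display gives \eqref{grad} with $\mathcal C\xi=\mathcal C_1(\xi,\omega)-\xi\cdot\nabla\nabla(u-\tu)$, where $\mathcal C_1(\xi,h)$ is the first variation of $\cR_Xh$. The bilinear map $\mathcal C_1:\mathcal E\times\cY\to\cY$ is bounded. For $h\in C_c^\infty$, it equals $\xi\cdot\nabla\cR h-\cR(\xi\cdot\nabla h)$. This is compact in $\xi$, because it contains no derivative of $\xi$ and its coefficients decay. The same holds for the second term of $\mathcal C$. Approximating $\omega$ in $\cY$ completes the proof.
\end{proof}

\subsection{Regularity of eigenfunctions}
By Proposition \ref{flow}, $U(t)$ is a strongly continuous group on $\mathcal E$. Hence $\cA=-\tu\cdot\nabla+\cF'(0)$ generates such a group. It is the realization of $A+K$ on $\mathcal E$. Let $\mathcal E_n$ be the subspace of the complexification of $\mathcal E$ on which $R_\theta=e^{in\theta}$.

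\begin{lem}\label{mero}
The resolvent of $\cA$ on $\mathcal E_n$ is meromorphic in $\re\lambda>0$. Each eigenvalue of $A+K$ on $H_n$ with $\re\lambda>0$ is an eigenvalue of $\cA$ on $\mathcal E_n$.
\end{lem}

\begin{proof}
Let $\re\lambda>0$. Suppose that $\{\xi_i\}$ is bounded in $\mathcal E_n$ and that $F_i=(\lambda-\cA)\xi_i$ converges. Then $\tu\cdot\nabla\xi_i$ is also bounded in $\mathcal E$. Along a subsequence, $\xi_i$ and $\tu\cdot\nabla\xi_i$ converge in $C^\alpha_{\rm loc}$, and $\mathcal C\xi_i$ converges in $\cY$. Let $G_i=\nabla\xi_i$. By \eqref{rep} and \eqref{sector},
\[
G_i\omega=f\,\tu\cdot\nabla\xi_i+g(in\xi_i+e_z\times\xi_i)
\]
converges in $\cY$. So does $\tr G_i$, because $(\lambda+\tu\cdot\nabla)\tr G_i=\nabla\cdot F_i$. By \eqref{grad},
\[
(\lambda+\tu\cdot\nabla)G_i+G_i\nabla\tu-(\nabla\tu)G_i
\]
converges in $\cY$. The operator acting on $G_i$ here is invertible on $\cY$. Indeed, the associated group is $G\mapsto(D\Phi_t\,G\,D\Phi_t^{-1})\circ\Phi_{-t}$, which has growth bound zero by Proposition \ref{flow}. Thus $\xi_i$ converges in $\mathcal E$.

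It follows that $\lambda-\cA$ is semi-Fredholm throughout $\re\lambda>0$. It is invertible for large $\lambda$. Hence it has index zero and a meromorphic inverse \cite[Chapter IV, Section 5]{Ka}.

For $F\in H_n\cap\mathcal E$, the equation $\lambda\xi=F+A\xi+K\xi$ shows that $\xi=(\lambda-\cA)^{-1}F$ lies in $L^2$. It is solenoidal by the equation for $\tr G$. Thus the two resolvents agree on a dense subspace of $H_n$. A pole of the resolvent on $H_n$ is therefore also a pole on $\mathcal E_n$, and hence an eigenvalue.
\end{proof}

\subsection{Construction of an unstable orbit}

\begin{lem}\label{orbit}
Let $n\ne0$, $\re\lambda>0$, $\xi_1\in\mathcal E_n$ and $\cA\xi_1=\lambda\xi_1$. Then \eqref{lag} has a real mild solution $\xi\in C((-\infty,t_*];\mathcal E)$ for some $t_*$. It is invariant under $R_{2\pi/n}$ and satisfies
\[
\xi(t)=2\re(e^{\lambda t}\xi_1)+o(e^{t\re\lambda})\quad\text{in }\mathcal E\text{ as }t\to-\infty .
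\]
\end{lem}

\begin{proof}
We write \eqref{lag} as $\xi_t=\cA\xi+\cF_2(\xi)$, where $\cF_2$ vanishes to second order and commutes with rotations. Choose $m$ such that $m\re\lambda$ exceeds the growth bound of $e^{t\cA}$. We seek an approximate solution
\[
\xi^{\rm ap}(t)=\sum_{1\le a+b\le m}e^{(a\lambda+b\bar\lambda)t}\xi_{ab}(t),\qquad\xi_{10}=\xi_1,\quad\xi_{ba}=\overline{\xi_{ab}},
\]
where $\xi_{ab}$ is a polynomial in $t$ with values in $\mathcal E_{(a-b)n}$. By the Taylor expansion of $\cF_2$, each new term solves equations of the form
\[
(\partial_t-\cA)\xi=t^ie^{\mu t}F,\qquad\mu=a\lambda+b\bar\lambda,
\]
with $F\in\mathcal E_{(a-b)n}$ given by the preceding terms. Since $\re\mu>0$, Lemma \ref{mero} provides the solution
\[
\operatorname*{Res}_{\mu'=\mu}\ \frac{i!\,e^{\mu't}}{(\mu'-\mu)^{i+1}}(\mu'-\cA)^{-1}F .
\]
It is $e^{\mu t}$ times a polynomial, even if $\mu$ is an eigenvalue. The resulting error $\mathsf r=\cA\xi^{\rm ap}+\cF_2(\xi^{\rm ap})-\xi^{\rm ap}_t$ is $o(e^{mt\re\lambda})$ as $t\to-\infty$.

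We set $\xi=\xi^{\rm ap}+\xi'$ and solve
\[
\xi'(t)=\int_{-\infty}^te^{(t-s)\cA}\big(\cF_2(\xi^{\rm ap}+\xi')-\cF_2(\xi^{\rm ap})+\mathsf r\big)(s)\dd s
\]
among real, continuous, $R_{2\pi/n}$-invariant functions with $\|\xi'(t)\|_{\mathcal E}\le e^{mt\re\lambda}$ for $t\le t_*$. On this set, the Lipschitz constant of the nonlinear term at time $s$ is $O(e^{s\re\lambda})$. Thus the right-hand side is a contraction for sufficiently negative $t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Lemmas \ref{eigen} and \ref{mero}, there are infinitely many $n$ with $|n|\ge3$ for which $\cA$ has an eigenfunction $\xi_1\in\mathcal E_n$ with $\re\lambda>\sigma_0$. The field $v_1=K\xi_1\in H_n$ is not zero. Otherwise $\xi_1$ would be an $L^2$-eigenfunction of $A$ with $\re\lambda>0$.

Let $\xi$ be given by Lemma \ref{orbit}, and let $w,v$ be given by \eqref{push}. As $t\to-\infty$, $w(t)\to\omega$ in $C^\alpha$ with uniformly bounded supports. Hence $v(t)\to u-u_\infty$ in $L^2\cap C^{1+\alpha}$. In particular, $v\circ X-v=(\nabla u)\xi+o(\|\xi\|_{\mathcal E})$ uniformly. Comparing this with Proposition \ref{analytic}, we obtain
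\begin{equation}\label{final}
u_\infty+v(t)=u+2\re(e^{\lambda t}v_1)+o(e^{t\re\lambda})\quad\text{in }L^\infty .
\end{equation}
The left-hand side solves \eqref{euler}. Therefore $e^{\lambda t}v_1$ solves the linearized equations in the sense of distributions. This proves (i).

By \eqref{final}, we can fix a time $t_0$ with $\pi_nv(t_0)\ne0$. Suppose that $v(t_0)$ is an $L^2$-limit of axisymmetric solenoidal fields. Their axes cannot escape to infinity, since the limit would then vanish. Thus $v(t_0)$ is axisymmetric about some line $\ell$. By its discrete symmetry, it is also axisymmetric about $O_{2\pi/n}\ell$. Rotations about two distinct lines generate either a group with unbounded orbits or all rotations about a point. Neither group fixes a non-zero solenoidal field in $L^2$. Hence $O_{2\pi/n}\ell=\ell$, and $\ell$ is the $z$-axis because $|n|\ge3$. This contradicts $\pi_nv(t_0)\ne0$.

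We translate $t_0$ to zero and return to the frame at rest as in \eqref{wave}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{edge} provides a level satisfying \eqref{hyp}, and Theorem \ref{key} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} K. Abe, Existence of vortex rings in Beltrami flows, \textit{Comm. Math. Phys.} 391 (2022); arXiv:2008.09345.

\bibitem{AW} K. Abe and K. Woo, The Kelvin--Hicks formula from the energy--Casimir principle, arXiv:2611.32919.

\bibitem{AO} D. Albritton and W. O\.za\'nski, Linear and nonlinear instability of vortex columns, arXiv:2310.20674.

\bibitem{Ben} T. B. Benjamin, The alliance of practical and analytical insights into the nonlinear problems of fluid mechanics, Lecture Notes in Math. 503, Springer, 1976.

\bibitem{CQYZZ} D. Cao, G. Qin, W. Yu, W. Zhan and C. Zou, Existence, uniqueness and stability of steady vortex rings of small cross-section, arXiv:2201.08232.

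\bibitem{CZ} D. Cao and W. Zhan, On the steady axisymmetric vortex rings for 3-D incompressible Euler flows, arXiv:2009.13210.

\bibitem{Choi} K. Choi, Stability of Hill's spherical vortex, \textit{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{CE} A. Constantin and J. Escher, Analyticity of periodic traveling free surface water waves with vorticity, \textit{Ann. of Math.} 173 (2011).

\bibitem{Dai} M. Dai, Floquet instability near a stationary Euler flow in 3D, arXiv:2609.30401.

\bibitem{Fr} L. E. Fraenkel, \textit{An Introduction to Maximum Principles and Symmetry in Elliptic Problems}, Cambridge Univ. Press, 2000.

\bibitem{FSV} S. Friedlander, W. Strauss and M. Vishik, Nonlinear instability in an ideal fluid, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997).

\bibitem{FV} S. Friedlander and M. Vishik, Instability criteria for steady flows of a perfect fluid, \textit{Chaos} 2 (1992).

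\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \textit{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{HF} Y. Hattori and Y. Fukumoto, Short-wavelength stability analysis of thin vortex rings, \textit{Phys. Fluids} 15 (2003).

\bibitem{JZ} L. Jin and M. Zworski, A local trace formula for Anosov flows, \textit{Ann. Henri Poincar\'e} 18 (2017).

\bibitem{Ka} T. Kato, \textit{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{LV} Y. Latushkin and S. Vasudevan, Eigenvalues of the linearized 2D Euler equations via Birman--Schwinger and Lin's operators, arXiv:1802.01813.

\bibitem{LS} S. Leibovich and K. Stewartson, A sufficient condition for the instability of columnar vortices, \textit{J. Fluid Mech.} 126 (1983).

\bibitem{LH} A. Lifschitz and E. Hameiri, Localized instabilities of vortex rings with swirl, \textit{Comm. Pure Appl. Math.} 46 (1993).

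\bibitem{LSB} A. Lifschitz, W. H. Suters and J. T. Beale, The onset of instability in exact vortex rings with swirl, \textit{J. Comput. Phys.} 129 (1996).

\bibitem{LZ} Z. Lin and C. Zeng, Unstable manifolds of Euler equations, \textit{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{Me} C. Mercier, Un crit\`ere n\'ecessaire de stabilit\'e hydromagn\'etique pour un plasma en sym\'etrie de r\'evolution, \textit{Nucl. Fusion} 1 (1960).

\bibitem{Si} B. Simon, \textit{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{SZ} J. Sj\"ostrand and M. Zworski, Lower bounds on the number of scattering poles, \textit{Comm. Partial Differential Equations} 18 (1993).

\bibitem{Ta} M. E. Taylor, \textit{Partial Differential Equations II}, 2nd ed., Springer, 2011.

\bibitem{Tu} B. Turkington, Vortex rings with swirl: axisymmetric solutions of the Euler equations with nonzero helicity, \textit{SIAM J. Math. Anal.} 20 (1989).

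\bibitem{Vi} M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, \textit{J. Math. Pures Appl.} 75 (1996).

\bibitem{WT} S. E. Widnall and C.-Y. Tsai, The instability of the thin vortex ring of constant vorticity, \textit{Philos. Trans. Roy. Soc. London Ser. A} 287 (1977).

\end{thebibliography}

\end{document}
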